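\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{step}{Step}
\newtheorem{sstep}{Step}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}

\title[Derived categories and $K$-equivalence]{Derived categories and $K$-equivalence of non-uniruled varieties}
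\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every non-uniruled projective variety of dimension at least $28$ has arbitrarily many smooth projective models which are $K$-equivalent to each other and have pairwise inequivalent derived categories. In particular, the DK conjecture fails for varieties of general type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Two smooth projective varieties are \emph{$K$-equivalent} if their canonical divisors have linearly equivalent pull-backs to a common resolution. They are \emph{$D$-equivalent} if their bounded derived categories of coherent sheaves are equivalent.

Bridgeland~\cite{Br} obtained threefold flops as moduli spaces of point-like objects, and deduced that they preserve the derived category. In the same spirit, Toda~\cite{To} realized the minimal model program of a surface by moduli spaces of stable objects. Behind both theorems is the expectation that the derived category follows the canonical divisor through birational transformations (cf.~\cite{Ka17}). The basic case of this expectation is the DK conjecture of Bondal--Orlov~\cite{BO} and Kawamata~\cite{Ka02}, which predicts a positive answer to the following question.

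\begin{question}\label{quest}
Are $K$-equivalent smooth projective varieties $D$-equivalent?
\end{question}

For varieties of general type, $D$-equivalence implies $K$-equivalence~\cite{Ka02}. A positive answer would therefore describe their Fourier--Mukai partners completely in birational terms. We show that the answer is negative in every birational class of general type of sufficiently large dimension.

\subsection{Main result}
Our result applies to all non-uniruled varieties.

\begin{thm}\label{thm:main}
Let $B$ be a non-uniruled smooth projective complex variety of dimension $n\ge 28$, and let $k\ge 1$. Then there are smooth projective varieties and birational morphisms
\begin{align*}
\pi_I\colon X_I\to B,\qquad I\subset\{1,\dots,k\},
\end{align*}
with the following properties:
\begin{itemize}
\item Each $\pi_I$ is an isomorphism outside finitely many points of $B$.
\item The maps $\pi_{I'}^{-1}\circ\pi_I\colon X_I\dashrightarrow X_{I'}$ are $K$-equivalences.
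\item If $I\neq I'$, then $D^b\Coh(X_I)$ and $D^b\Coh(X_{I'})$ are not equivalent.
\end{itemize}
\end{thm}

The last statement concerns arbitrary equivalences. No compatibility with the morphisms to $B$ is assumed.

\begin{exam}
Let $B$ be an abelian variety of dimension $28$, or a smooth hypersurface of degree at least $31$ in $\bP^{29}$. The $X_I$ have the common minimal model $B$, and every divisorial valuation has the same discrepancy on all of them. They have $2^k$ different derived categories.
\end{exam}

Together with~\cite{Ka02}, the theorem gives:

\begin{cor}
On the smooth projective models of any variety of general type of dimension at least $28$, $D$-equivalence is strictly finer than $K$-equivalence. The number of $D$-equivalence classes in a $K$-equivalence class of such models is not bounded.
\end{cor}

The canonical divisors of our varieties are not nef. Thus we do not decide Question~\ref{quest} for minimal models, such as Calabi--Yau manifolds, or for a single flop. We do not claim that the bound $28$ is optimal.

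\subsection{Technical ingredients}
The first problem is to find an invariant which separates $K$-equivalent varieties. We use the \emph{product} in the Hochschild cohomology of certain open subsets. We construct two smooth fans with the same support, and two torus weights, such that the product of the corresponding weight spaces vanishes for one fan but not for the other.

The second problem is that the varieties in Theorem~\ref{thm:main} have no torus action. We complete the two fans to $K$-equivalent modifications $X_0,Y_0\to\bA^n$ which are isomorphisms outside the origin. These can be inserted at any point of $B$. If the point lies on no rational curve, then no $K$-trivial curve leaves the exceptional fiber. After some auxiliary blow-ups, this forces every equivalence to be local at that point. Its kernel can then be moved to toric modifications of $\bP^n$, where it is automatically torus invariant and the product gives a contradiction.

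\subsection{Relation to existing works}
Question~\ref{quest} has a positive answer for threefolds~\cite{Br}, \cite{Ka02}, and for hyperk\"ahler varieties of several deformation types~\cite{MSYZ}, \cite{HS}, \cite{DWZ}. Zhang--Zhang~\cite{ZZ} recently disproved the companion conjecture that a $K$-\emph{inequality} induces a fully faithful functor. Their examples are strict inequalities, and the obstructions come from exceptional objects and the Euler pairing. They also pass from a local model to a projective one, by means of a map to an abelian variety.

It is stated in~\cite[Theorem~5]{Ka16} that every $K$-equivalence of projective toric varieties is a composition of flops. Our local models contradict this statement. We locate the gap in its proof in Remark~\ref{rmk:gap}.

The fans were suggested by Sch\"onhardt's non-triangulable polyhedron~\cite{Sch}. To equalize their discrepancies we use Ewald's canonical extension, also called the simplicial wedge~\cite{Ew}, \cite{BBCG}. The combinatorial product which we compute is familiar from moment-angle complexes~\cite{Bas}. Other obstructions to connecting toric varieties by flops appear in~\cite{Sa} and~\cite{Flip}, where the varieties are not all projective, and in~\cite{FS}, where the intermediate varieties are required to be smooth.

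\subsection{Plan of the paper}
Section~\ref{sec:back} collects facts on Fourier--Mukai kernels and toric varieties. The local models are built in Section~\ref{sec:local}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}. Two finite computations are postponed to Section~\ref{sec:tech}.

\subsection{Notation and convention}
We work over $\bC$, and equivalences are exact and $\bC$-linear. A curve is \emph{$K$-trivial} if the canonical divisor has degree zero on it. We identify a ray with its primitive generator, and a simplicial cone with the set of its rays, often written as a word. The support of a fan $\Theta$ is $|\Theta|$, its toric variety is $X(\Theta)$, and the torus is $\bT$. A \emph{wall} is a cone of codimension one. An interior wall is called $K$-trivial if its invariant curve is.

\section{Background}\label{sec:back}

\subsection{Fourier--Mukai kernels}
Let $X$, $Y$ be smooth projective varieties of dimension $n$, and let $\Phi\colon D^b\Coh(X)\to D^b\Coh(Y)$ be an equivalence. By Orlov's theorem it has a kernel $\eE$, unique up to isomorphism. Let $W\subset X\times Y$ be the support of $\eE$. Its fiber $W_z$ over $z\in X$ is the support of $\Phi(\oO_z)$, and its fiber over $z'\in Y$ is the support of $\Phi^{-1}(\oO_{z'})$. We use the following facts, which are symmetric in $X$ and $Y$.

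\begin{itemize}
\item[(F1)] Each $W_z$ is non-empty and connected, and every curve in it is $K$-trivial \cite[Section~6.2]{Huy}.
\item[(F2)] The set of $z$ for which $W_z$ is a point is open. Over it, $W$ is the graph of an isomorphism onto the analogous open subset of $Y$, and $\eE$ is a shifted line bundle on this graph \cite[Lemma~4.5, Corollaries~5.23 and~6.14]{Huy}.
\item[(F3)] If $H^1(\oO_X)=H^1(\oO_Y)=0$, then for every $g\in\mathrm{Aut}^0(X)$ there is $g'\in\mathrm{Aut}^0(Y)$ with $(g,g')^*\eE\cong\eE$ \cite[Th\'eor\`eme~4.18]{Ro}, \cite{PS}.
\end{itemize}
We also use the criteria of Bondal--Orlov and Bridgeland \cite[Propositions~7.1 and~7.11]{Huy}.
\begin{itemize}
\item[(F4)] A Fourier--Mukai functor $\Phi$ is an equivalence if and only if the objects $F_z=\Phi(\oO_z)$ satisfy $\Hom(F_z,F_z)=\bC$, $F_z\otimes\omega_Y\cong F_z$, and $\Ext^i(F_{z_1},F_{z_2})=0$ unless $z_1=z_2$ and $0\le i\le n$.
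\end{itemize}

\subsection{Hochschild cohomology}
For a smooth variety $U$, we set
\begin{align*}
\HH(U)=\Ext^*_{U\times U}(\oO_{\mathrm{diag}},\oO_{\mathrm{diag}}),\qquad
\HT(U)=\bigoplus_{i,j}H^i(U,{\textstyle\bigwedge^j}T_U).
\end{align*}
These are rings under the Yoneda product and the wedge product. By a theorem of Kontsevich and Calaque--Van den Bergh~\cite{CV}, the Hochschild--Kostant--Rosenberg map, twisted by the square root of the Todd class, is a ring isomorphism $\HT(U)\cong\HH(U)$. It is canonical, so it commutes with automorphisms of $U$.

\begin{defi}
Open subsets $U\subset X$ and $U'\subset Y$ are \emph{matched} by $\eE$ if $W\cap(U\times Y)=W\cap(X\times U')$.
\end{defi}

\begin{lem}\label{lem:HH}
If $U$ and $U'$ are matched, there is a ring isomorphism $\HT(U)\cong\HT(U')$. It intertwines $g^*$ and $g'^*$ for any automorphisms $g$ of $X$ and $g'$ of $Y$ which preserve $U$, $U'$ and satisfy $(g,g')^*\eE\cong\eE$.
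\end{lem}
\begin{proof}
Convolution with the invertible kernel $\eE$ is an equivalence from $D^b\Coh(U\times X)$ to $D^b\Coh(U\times Y)$. It takes $\oO_{\mathrm{diag}}$ to $\eE|_{U\times Y}$. The same holds for the other factor. Since $U$ and $U'$ are matched, we obtain ring isomorphisms
\begin{align*}
\HH(U)\cong\Ext^*_{U\times Y}(\eE,\eE)=\Ext^*_{X\times U'}(\eE,\eE)\cong\HH(U').
\end{align*}
The composition depends only on the isomorphism class of $\eE$. The last assertion follows by transport of structure.
\end{proof}

\subsection{Cohomology on toric varieties}
Let $\Theta$ be a smooth fan in a lattice $N$, not necessarily complete. Let $A_\Theta$ be the function on $|\Theta|$ which is linear on cones and equals $1$ at every ray. If $|\Theta|=|\Theta'|$ and $A_\Theta=A_{\Theta'}$, then the canonical divisors of $X(\Theta)$ and $X(\Theta')$ agree on a common refinement. A wall is $K$-trivial if and only if $A_\Theta$ is linear across it.

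An element $\xi\in\bigwedge^jN_{\bC}$ defines an invariant polyvector field. It vanishes along the divisor $D_\rho$ of a ray $\rho$ if and only if $\rho\wedge\xi=0$. For $m\in N^\vee$, a non-zero field $\chi^m\xi$ is regular along $D_\rho$ if and only if
\begin{align}\label{eq:regular}
m(\rho)\ge0,\qquad\text{or}\qquad m(\rho)=-1\ \text{ and }\ \rho\wedge\xi=0.
\end{align}
We write $\HT(\Theta)_m$ for the weight $m$ part of $\HT(X(\Theta))$.

\begin{lem}\label{lem:van}
Let $\rho$ be a ray of $\Theta$.

(i) If $m(\rho)\ge0$, then deleting the cones which contain $\rho$ does not change $\HT(\Theta)_m$.

(ii) If $m(\rho)\le-2$ and every maximal cone contains $\rho$, then $\HT(\Theta)_m=0$.

(iii) Suppose that $m(\rho)\le-2$. Let $\Theta_0$ be a subfan such that $\Theta\setminus\Theta_0$ is stable under adding and removing $\rho$. Then $\HT(\Theta)_m\cong\HT(\Theta_0)_m$.
\end{lem}
\begin{proof}
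Take the \v{C}ech complex of the affine cover given by the maximal cones. By (\ref{eq:regular}), in case (i) its weight $m$ part is unchanged when $D_\rho$ is removed. In case (ii) that part is zero. For (iii), let $\Theta_1$ be the subfan generated by $\Theta\setminus\Theta_0$. Both $\Theta_1$ and $\Theta_0\cap\Theta_1$ are stable under adding $\rho$. Now use (ii) and the Mayer--Vietoris sequence.
\end{proof}

For a set of rays $R$, let $C(\Theta,R)$ be the exterior algebra on symbols $\epsilon_\rho$, $\rho\in R$, modulo the monomials which are not cones of $\Theta$. Its differential is multiplication by $\sum_{\rho\in R}\epsilon_\rho$. Up to a shift by one, it is the reduced cochain complex of the simplicial complex induced on $R$. For an invariant divisor $D$, let $R(D)$ be the set of rays at which $D$ has a negative coefficient.

\begin{lem}\label{lem:cochain}
We have $H^*(X(\Theta),\oO(D))^{\bT}\cong H^*(C(\Theta,R(D)))$. If $D\le D'$ and $R(D)=R(D')$, then $\oO(D)\subset\oO(D')$ induces the identity. If $R(D+D')$ is the disjoint union of $R(D)$ and $R(D')$, then the cup product is induced by the exterior product.
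\end{lem}
\begin{proof}
Regard $\Theta$ as a finite topological space whose open sets are the subfans. Since the chart of a cone is affine, the left hand side is the cohomology of the sheaf of invariant sections on this space, compatibly with products. The stalk of that sheaf at $\sigma$ is $\bC$ if $\sigma\cap R(D)=\emptyset$, and zero otherwise. It has the flasque resolution $\Theta_0\mapsto C(\Theta_0,R(D))$, whose stalks are Koszul complexes. In the last situation, the exterior product is a chain map which extends the multiplication of sections.
\end{proof}

\section{Construction of local models}\label{sec:local}

We fix $n\ge28$. A simplicial fan whose maximal cones have full dimension is called \emph{regular} if there is a function $h$ on its rays with the following property: for every maximal cone $\sigma$, the linear function which agrees with $h$ on $\sigma$ is strictly smaller than $h$ at all the other rays. Star subdivisions preserve regularity.

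\subsection{Two fans with the same support}
Let $N$ be the abelian group generated by eleven vectors $a,b,c,d,p,q,r,s,t,x,y$, subject to
\begin{equation}\label{eq:rel}
\begin{aligned}
b+d&=a+c, & q+t&=a+c, & t+a+b&=y,\\
y+a+c&=p+r,\quad & x+t&=q+s,\quad & x+b&=r+t+c.
\end{aligned}
\end{equation}
It is free with basis $a,b,c,q,r$. It has an involution $\iota$ which exchanges $a$ with $b$ and $c$ with $d$, and fixes the other generators.

Let $\Sigma$ consist of the following nineteen cones and their faces:
\begin{equation}\label{eq:cones}
\begin{gathered}
abc\cdot\{qr,pr\},\qquad acd\cdot\{qs,st,pt\},\qquad ac\cdot\{qrs,rst,prt\},\\
\{a,c\}\cdot\{qrsx,prty\},\\
bc\cdot\{rst,rty,pty,pry\},\qquad ad\cdot\{qrx,rsx,qsx\}.
\end{gathered}
\end{equation}
Here a product stands for all concatenations. Put $e=p+q$, and let $\Delta$ be obtained from $\Sigma$ by adding $\{abc,acd\}\cdot\{pe,qe\}$ and their faces. We set $\Sigma'=\iota(\Sigma)$ and $\Delta'=\iota(\Delta)$.

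\begin{prop}\label{prop:fans}
The collections $\Delta$, $\Delta'$ are smooth regular fans, and
\begin{align*}
|\Sigma|=|\Sigma'|,\qquad|\Delta|=|\Delta'|.
\end{align*}
The fans $\Delta$ and $\Delta'$ have the same cones on the boundary of $|\Delta|$. These include $qs$, $bs$ and $bq$.
\end{prop}
\begin{proof}
See Subsection~\ref{pf:fans}.
\end{proof}

\subsection{Equalizing the discrepancies}
Put $w=(n+1)r$, and let $V$ consist of the eleven generators together with $e$ and $w$. The auxiliary vector $w$ is not a generator of any cone. Its role is to adjust the dimension. We assign multiplicities as follows:
\begin{align*}
\begin{array}{c|ccccccccccc|cc}
v&a&b&c&d&p&q&r&s&t&x&y&e&w\\ \hline
\mu(v)&2&2&2&2&9&2&1&3&2&3&6&1&n-27
\end{array}
\end{align*}
The first eleven values satisfy (\ref{eq:rel}), so they are the values of a linear function $\ell$ on $N$.

For each $v\in V$, adjoin to $N$ new vectors $v_1,\dots,v_{\mu(v)}$, called the \emph{copies} of $v$, subject to $v=\sum_jv_j$. The resulting lattice is
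\begin{align*}
\wt N=N\oplus\bigoplus_{v\in V,\ j\ge2}\bZ v_j,
\end{align*}
of rank $5+23+(n-28)=n$. For a set $J$ of copies, let $\ol J\subset V$ be the set of $v$ all of whose copies are in $J$. We define
\begin{align*}
\wt\Delta=\{J:\ol J\in\Delta\},\qquad
\Lambda=\{J:\ol J\in\Sigma,\ w_1\notin J\},
\end{align*}
and similarly $\wt\Delta'$, $\Lambda'$. Let $\Pi\subset\Lambda\cap\Lambda'$ consist of those $J$ for which $\ol J$ is contained in $qs$, $bs$ or $bq$.

\begin{lem}\label{lem:wedge}
The collections $\wt\Delta$, $\wt\Delta'$ are smooth regular fans with the same support $S$, and $A_{\wt\Delta}=A_{\wt\Delta'}$. They have the same cones on $\partial S$, including all the cones of $\Pi$. Moreover $|\Lambda|=|\Lambda'|$.
\end{lem}
\begin{proof}
Every point of $\wt N_{\bR}$ has a unique expression
\begin{align}\label{eq:unique}
u+\sum_{v,j}\gamma_{v,j}v_j,\qquad u\in N_{\bR},\quad\min_j\gamma_{v,j}=0\ \text{ for all }v.
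\end{align}
For a lattice point, $u$ and the $\gamma_{v,j}$ are integral. If $u\in|\Delta|$, write $u$ in a cone of $\Delta$ and replace each $v$ by $\sum_jv_j$. This is the unique way to write (\ref{eq:unique}) as a non-negative combination of a set $J\in\wt\Delta$. Hence $\wt\Delta$ is a smooth fan, and $S$ is given by $u\in|\Delta|$. The subset $|\Lambda|$ is given by $u\in|\Sigma|$ and $\gamma_{w,1}=0$. A cone $J$ lies on $\partial S$ exactly when $\ol J$ lies on $\partial|\Delta|$. The statements on supports and boundaries now follow from Proposition~\ref{prop:fans}.

The value of $A_{\wt\Delta}$ at (\ref{eq:unique}) is $A(u)+\sum\gamma_{v,j}$, where $A$ is linear on the cones of $\Delta$ and equals $\mu$ on its rays. The function $A$ equals $\ell$ on $|\Sigma|$. It is also linear on the cone spanned by $a,b,c,d,p,e$, and on the one spanned by $a,b,c,d,q,e$. Thus $\Delta'$ gives the same function.

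Finally, let $h$ be a function showing that $\Delta$ is regular, and choose $h(w)\gg0$. Put $\wt h(v_j)=h(v)/\mu(v)$. A maximal cone $J$ omits exactly one copy of each $v$ outside the maximal cone $\ol J$. Let $l$ be the linear function which agrees with $\wt h$ on $J$. Then $l|_N$ agrees with $h$ on $\ol J$, and at the omitted copy of $v$ we have $\wt h-l=h(v)-l(v)>0$.
\end{proof}

Extend $\ell$ to $\wt N$ by $\ell(v_j)=1$ for $j\ge2$. Then
\begin{align}\label{eq:ell}
\ell(e)=11,\qquad\ell(w_1)=29,\qquad\ell=1\ \text{ on all other copies}.
\end{align}

\subsection{Completion over an affine space}
By (\ref{eq:ell}), all the copies lie in the open half space $\ell>0$. Complete $\ell$ to a basis of the dual lattice, and add large multiples of $\ell$ to the other basis vectors. The dual basis then spans a smooth cone $\sigma_0$ which contains all the copies in its interior. We identify its toric variety with $\bA^n$.

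\begin{prop}\label{prop:model}
There are smooth subdivisions $\Theta\supset\wt\Delta$ and $\Theta'\supset\wt\Delta'$ of $\sigma_0$ with the following properties.

(i) The varieties $X_0=X(\Theta)$ and $Y_0=X(\Theta')$ are projective over $\bA^n$, and isomorphic to it outside the origin. We have $A_\Theta=A_{\Theta'}$.

(ii) No wall between a maximal cone of $\Lambda$ and a maximal cone outside $\Lambda$ is $K$-trivial. The same holds for $\Lambda'\subset\Theta'$.

(iii) Every cone of $\Pi$ is a face of a common maximal cone of $\Theta$ and $\Theta'$ which has no $K$-trivial wall in either fan.
\end{prop}
\begin{proof}
Consider the polyhedron of linear functions which are at most $\wt h$ on the rays of $\wt\Delta$, and at most a large constant on the rays of $\sigma_0$. Its outer normal fan $\Theta_1$ is a projective subdivision of $\sigma_0$ containing $\wt\Delta$. It does not subdivide the proper faces of $\sigma_0$. In the same way we obtain $\Theta_1'\supset\wt\Delta'$.

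Let $\Omega$ be the common refinement of $\Theta_1$ and $\Theta_1'$ on $\sigma_0\setminus\mathrm{int}(S)$. The two fans already agree on $\partial S$, so $\wt\Delta\cup\Omega$ and $\wt\Delta'\cup\Omega$ are fans. Restrict a strictly convex support function of $\Theta_1'$ to $|\Omega|$, and extend it linearly over the cones of $\wt\Delta$. On each cone of $\Theta_1$, the result is strictly convex for the induced subdivision. Hence $\wt\Delta\cup\Omega$ is projective over $\Theta_1$, and so over $\sigma_0$. The same argument applies to $\wt\Delta'\cup\Omega$.

Resolve the singular cones by star subdivisions which leave all smooth cones unchanged \cite[Theorem~11.1.9]{CLS}. These take place in $\Omega$, so we perform the same ones in both fans. Now (i) holds by Lemma~\ref{lem:wedge}. It is preserved by blowing up fixed points which belong to maximal cones outside $S$.

Blow up each of these fixed points once. Then every maximal cone outside $S$ has at most one wall on $\partial S$. For each wall $\tau\subset\partial S$, repeatedly blow up the fixed point on the outer side of $\tau$. Each blow-up increases the canonical degree of the curve of $\tau$ by $n-1$, so we can make this degree positive in both fans. The other walls of the last outer cone correspond to lines in the last exceptional divisor, and have canonical degree $-(n-1)$. This proves (iii), and also (ii) for walls on $\partial S$.

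For the remaining walls in (ii), the cone outside $\Lambda$ belongs to $\wt\Delta$ and contains $e$ or $w_1$. Since $A_\Theta=\ell$ on $|\Lambda|$, the function $A_\Theta$ is not linear across such a wall by (\ref{eq:ell}).
\end{proof}

\subsection{The product of polyvector fields}
Adjoin one more basis vector $o$ to $\wt N$, and consider the fans
\begin{align*}
\Lambda_o=\Lambda\cup\{J\cup\{o\}:J\in\Pi\},\qquad
\Lambda'_o=\Lambda'\cup\{J\cup\{o\}:J\in\Pi\}.
\end{align*}
Thus we have an open subset
\begin{align}\label{eq:open}
X(\Lambda_o)=\bigl(X(\Lambda)\times\mathbb{G}_m\bigr)\cup\bigl(X(\Pi)\times\bA^1\bigr)\subset X_0\times\bP^1,
\end{align}
and similarly for $\Lambda'_o$. The following proposition distinguishes the two models.

\begin{prop}\label{prop:product}
There are weights $m_1,m_2\in(\wt N\oplus\bZ o)^\vee$ such that
\begin{align*}
\HT(\Lambda_o)_{m_1}\cdot\HT(\Lambda_o)_{m_2}\neq0,\qquad
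\HT(\Lambda'_o)_{m_1}\cdot\HT(\Lambda'_o)_{m_2}=0.
\end{align*}
\end{prop}
\begin{proof}
See Subsection~\ref{pf:product}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Kernels on the local models}
Gluing $X_0$ and $Y_0$ to $\bP^n\setminus\{0\}$, we obtain $K$-equivalent smooth projective toric varieties $\ol X_0$ and $\ol Y_0$.

\begin{prop}\label{prop:toric}
There is no equivalence $D^b\Coh(\ol X_0)\to D^b\Coh(\ol Y_0)$ which sends $\oO_z$ to $\oO_z$ for all $z\in\bT$.
\end{prop}
\begin{proof}
Suppose that there is one, with kernel $\eE$ and support $W$. For $g\in\bT$, take $g'$ as in (F3). Since $(g,g')$ preserves $W$, and $W$ is the diagonal over $\bT$, we have $g'=g$. Hence $W$ and the isomorphism class of $\eE$ are invariant under the diagonal action of $\bT$.

Let $z_\sigma$ be the fixed point of a maximal cone $\sigma$. The fiber $W_{z_\sigma}$ is a connected union of orbit closures. By (F1), any two of its fixed points are joined by a chain of $K$-trivial invariant curves. Taking limits along one-parameter subgroups, we also see that it contains the fixed point of every maximal cone whose interior meets that of $\sigma$. Since $|\Lambda|=|\Lambda'|$, Proposition~\ref{prop:model} gives:
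\begin{itemize}
\item If $\sigma\in\Lambda$, then all the fixed points of $W_{z_\sigma}$ lie in $X(\Lambda')$.
\item If $\sigma$ is as in Proposition~\ref{prop:model}~(iii), then the only fixed point of $W_{z_\sigma}$ is that of $\sigma$.
\end{itemize}

Now let $(z,z')\in W$, with $z$ in the affine chart of $\sigma$. By Borel's fixed point theorem, the orbit closure of $(z,z')$ contains a fixed point lying over $z_\sigma$. Any invariant open set which contains its second coordinate also contains $z'$. In the first case above, this shows that $z'\in X(\Lambda')$. In the second case it shows that $W_z$ lies in the affine chart of $\sigma$. Being connected and complete, $W_z$ is then a point, and this point is $z$.

The same arguments apply to the other projection. Hence $X(\Lambda)$ is matched with $X(\Lambda')$, and $X(\Pi)$ is matched with itself. The kernel $\eE\boxtimes\oO_{\mathrm{diag}}$ defines an equivalence between $\ol X_0\times\bP^1$ and $\ol Y_0\times\bP^1$. By (\ref{eq:open}), it matches $X(\Lambda_o)$ with $X(\Lambda'_o)$. Lemma~\ref{lem:HH} gives a ring isomorphism $\HT(X(\Lambda_o))\cong\HT(X(\Lambda'_o))$ which preserves weights. This contradicts Proposition~\ref{prop:product}.
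\end{proof}

\begin{rmk}\label{rmk:gap}
A toric flop induces an equivalence of the associated stacks which fixes the points of the torus \cite[Theorem~1]{Ka16}. Hence $\ol X_0\dashrightarrow\ol Y_0$ is not a composition of toric flops, contrary to \cite[Theorem~5]{Ka16}. (We use the numbering of the arXiv version.)

The proof of that theorem rests on \cite[Lemma~10~(2)]{Ka16}, which asserts that a wall of one fan which is not a wall of the other is $K$-trivial. The reason given is that such a wall meets the interior of a maximal cone of the other fan. It can, however, be covered by several walls instead. In our example $abcq$ is a wall of $\Delta$ but not of $\Delta'$, and it is contained in $abdq\cup bcdq$. The walls $J$ of $\Theta$ with $\ol J=abcq$ and $w_1\notin J$ are not walls of $\Theta'$. By Proposition~\ref{prop:model}~(ii), they are not $K$-trivial.
\end{rmk}

\subsection{General points of $B$}
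Let $B$ be as in Theorem~\ref{thm:main}. We call a point of $B$ \emph{general} if it lies on no rational curve. The other points lie in a countable union of proper closed subsets. By~\cite{MM}, if an irreducible curve $C$ has $K_B\cdot C<0$, then there is a rational curve through each point of $C$. Thus
\begin{align}\label{eq:MM}
K_B\cdot C\ge0\quad\text{if }C\text{ passes through a general point}.
\end{align}

\begin{lem}\label{lem:points}
For any $M$ there are distinct general points $\beta_1,\dots,\beta_M\in B$ with the following property. If a birational map $\psi\colon B\dashrightarrow B$ is a local isomorphism at three of them, and maps these three into $\{\beta_1,\dots,\beta_M\}$, then $\psi=\mathrm{id}$.
\end{lem}
\begin{proof}
We first claim that, for general points $\beta$ and $\beta'$, only countably many birational maps are regular at $\beta$ with value $\beta'$. This is Mori's bend and break argument. The Hilbert scheme of $B\times B$ has countably many components. So if the claim fails, there are a smooth curve $C$ and a non-constant family of birational maps
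\begin{align*}
\Psi\colon C\times B\dashrightarrow B
\end{align*}
which is regular along $C\times\{\beta\}$ and contracts it to $\beta'$. Let $\ol C$ be the smooth completion of $C$. If $\Psi$ is regular along $\ol C\times\{\beta\}$, the rigidity lemma shows that the family is constant. Otherwise, resolve $\Psi$ by blow-ups with smooth centers. The fiber over a point of indeterminacy in $\ol C\times\{\beta\}$ is rationally chain connected. Its image contains $\beta'$ and is not a point. This contradicts the generality of $\beta'$, and proves the claim.

Suppose that $\beta_1,\dots,\beta_{j-1}$ have been chosen. Let $G_j$ be the set of birational maps which are local isomorphisms at one of these points and send it to one of these points. It is countable and closed under inverses. Choose a new general point $\beta_j$ such that every $\psi\in G_j\setminus\{\mathrm{id}\}$ is regular at $\beta_j$ and satisfies $\psi(\beta_j)\notin\{\beta_1,\dots,\beta_j\}$.

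Let $\psi$ be as in the statement, with three pairs $(i,i')$ such that $\psi(\beta_i)=\beta_{i'}$. An index occurs in at most two pairs, so the three numbers $\max(i,i')$ are not all equal. Let $j$ be the largest. Then $\psi\in G_j$, and $\psi$ or $\psi^{-1}$ sends $\beta_j$ into $\{\beta_1,\dots,\beta_j\}$. Hence $\psi=\mathrm{id}$.
\end{proof}

\subsection{Construction of $X_I$}
Let $\nu$ be the number of exceptional divisors of $X_0\to\bA^n$, which is the same for $Y_0$. Let $\rho(B)$ be the Picard number of $B$. We take points as in Lemma~\ref{lem:points}, with
\begin{align*}
M=k+k\nu+\rho(B)+3.
\end{align*}
For $i\le k$, choose an \'etale map from a neighborhood of $\beta_i$ to $\bA^n$ for which $\beta_i$ is the only preimage of the origin. We define $\pi_I\colon X_I\to B$ by the following modifications:
\begin{itemize}
\item At $\beta_i$ with $i\le k$, take the pull-back of $X_0$ if $i\in I$, and the pull-back of $Y_0$ if $i\notin I$.
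\item At $\beta_i$ with $i>k$, take the ordinary blow-up.
\end{itemize}
By Proposition~\ref{prop:model}~(i), each modification is the blow-up of an ideal cosupported at $\beta_i$. So the $X_I$ are smooth and projective. They are $K$-equivalent because $A_\Theta=A_{\Theta'}$. It remains to prove the last assertion of Theorem~\ref{thm:main}.

\begin{prop}
If $I\neq I'$, then $X_I$ and $X_{I'}$ are not $D$-equivalent.
\end{prop}
\begin{proof}
Write $X=X_I$ and $Y=X_{I'}$. Suppose that there is an equivalence $\Phi$, with kernel $\eE$ and support $W$. Let $E_i\subset X$ and $E_i'\subset Y$ be the fibers over $\beta_i$.

\begin{step}\label{step:curves}
An irreducible $K$-trivial curve which meets $E_i$ is contained in $E_i$.
\end{step}
Since $B$ is smooth, $K_X-\pi_I^*K_B$ is an effective divisor with support $\bigcup_jE_j$. By (\ref{eq:MM}), a curve which meets $E_i$ without being contained in it has positive canonical degree. In particular, no $K$-trivial curve meets $E_i\cong\bP^{n-1}$ for $i>k$. The same statements hold on $Y$.

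\begin{step}\label{step:id}
The support $W$ is generically the diagonal of $B$.
\end{step}
Let $z\in E_i$ with $i>k$, and let $z'\in W_z$. By (F1) and Step~\ref{step:curves}, the fiber of $W$ over $z'$ is $\{z\}$. By (F2), $W$ defines a birational map $f\colon X\dashrightarrow Y$ which is an open immersion near $\bigcup_{i>k}E_i$. The divisors $f(E_i)$, $i>k$, are disjoint projective spaces with normal bundle $\oO(-1)$.

At most $k\nu$ of them lie in $E_1'\cup\dots\cup E_k'$. If $f(E_i)$ is not contained in any $E_j'$, then it is disjoint from all of them. Indeed, otherwise one of its lines would give a rational curve through some $\beta_j$. The divisors of this last kind are linearly independent in $\mathrm{NS}(B)_{\bR}$, as we see by intersecting them with their lines. So there are at most $\rho(B)$ of them.

By the choice of $M$, there are three indices $i>k$ such that $f(E_i)=E_j'$ for some $j>k$. For these indices, the birational map of $B$ induced by $f$ is a local isomorphism taking $\beta_i$ to $\beta_j$. It is the identity by Lemma~\ref{lem:points}.

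\begin{step}\label{step:local}
Localization of the kernel.
\end{step}
After exchanging $X$ and $Y$, we may choose $i\in I\setminus I'$. Write $\beta$, $E$, $E'$ for $\beta_i$, $E_i$, $E_i'$. For $z\in E$, the fiber $W_z$ meets $E'$ by Step~\ref{step:id}. By (F1) and Step~\ref{step:curves}, it is contained in $E'$. The symmetric statement also holds.

Consider the image of $W$ in $B\times B$. It contains the diagonal, both of its projections have connected fibers, and both fibers over $\beta$ are points. By semicontinuity, the fibers are points over a neighborhood $B^\circ$ of $\beta$. We take $B^\circ$ so small that it contains no other $\beta_j$ and the \'etale map to $\bA^n$ is defined on it. Let $X^\circ$, $Y^\circ$ be its preimages.

By (F2), over $B^\circ\setminus\{\beta\}$ the kernel $\eE$ is a shifted line bundle on the diagonal. This line bundle extends across $\beta$. After shifting $\eE$ and shrinking $B^\circ$, we therefore have
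\begin{align}\label{eq:diag}
\eE\cong\oO_{\mathrm{diag}}\quad\text{on}\quad(X^\circ\times Y^\circ)\setminus(E\times E').
\end{align}

\begin{step}
Transfer to the local models.
\end{step}
We identify $E$, $E'$ with the exceptional fibers of $\ol X_0$, $\ol Y_0$. The morphism $X^\circ\times Y^\circ\to\ol X_0\times\ol Y_0$ is \'etale, and is an isomorphism over $E\times E'$. Remove from its source the preimage of the non-diagonal components of $B^\circ\times_{\bA^n}B^\circ$. This is a closed set disjoint from the support of $\eE$. Perfect complexes glue along such an elementary Nisnevich square (cf.~\cite{TT}). By (\ref{eq:diag}), we obtain an object
\begin{align*}
\eE_0\in D^b\Coh(\ol X_0\times\ol Y_0)
\end{align*}
which pulls back to $\eE$ and is $\oO_{\mathrm{diag}}$ outside $E\times E'$.

Let $\Phi_0$ be the functor with kernel $\eE_0$. For $z\notin E$ we have $\Phi_0(\oO_z)\cong\oO_z$. For $z\in E$, the object $\Phi_0(\oO_z)$ is supported on $E'$ and pulls back to $\Phi(\oO_z)$. \'Etale pull-back identifies the derived categories of $\ol Y_0$ and $Y$ with supports in $E'$, and commutes with tensoring by the canonical bundles. So the conditions in (F4) pass from $\Phi$ to $\Phi_0$. Thus $\Phi_0$ is an equivalence, which contradicts Proposition~\ref{prop:toric}.
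\end{proof}

\section{Some technical results}\label{sec:tech}

\subsection{Proof of Proposition~\ref{prop:fans}}\label{pf:fans}
\begin{proof}
Let $\widehat\Sigma$ be obtained from $\Sigma$ by adding $abcpq$, $acdpq$ and their faces. Then $\Delta$ is its star subdivision at the $\iota$-invariant vector $e$. So it suffices to prove the assertions for $\widehat\Sigma$ in place of $\Delta$.

Each of the $21$ maximal cones is a basis of $N$. Indeed, if we set its five vectors to zero, the other six are seen to vanish one at a time from (\ref{eq:rel}) and its consequence $x+a=r+t+d$.

Let $\mathcal{P}$ be the set of non-negative functions on the eleven generators for which the differences between the left and the right hand sides of (\ref{eq:rel}), read row by row, are
\begin{align*}
19,\quad4,\quad2,\quad1,\quad5,\quad13.
\end{align*}
Two such functions differ by a linear function on $N_{\bR}$, so $\mathcal{P}$ is a polyhedron in an affine space over $N_{\bR}^\vee$. Each row of the following table is a point of $\mathcal{P}$ which vanishes exactly on the indicated cone.
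{\small
\begin{align*}
\begin{array}{c|rrrrrrrrrrr}
&a&b&c&d&p&q&r&s&t&x&y\\ \hline
abcqr&0&0&0&19&1&0&0&16&4&17&2\\
abcpr&0&0&0&19&0&1&0&13&3&16&1\\
acdqs&0&19&0&0&17&0&3&0&4&1&21\\
acdst&0&19&0&0&1&4&15&0&0&9&17\\
acdpt&0&19&0&0&0&4&16&1&0&10&17\\
acqrs&0&16&0&3&17&0&0&0&4&1&18\\
acrst&0&4&0&15&1&4&0&0&0&9&2\\
acprt&0&3&0&16&0&4&0&1&0&10&1\\
aqrsx&0&19&1&1&22&0&0&0&5&0&22\\
cqrsx&1&18&0&2&22&0&0&0&5&0&22\\
aprty&0&2&1&18&0&5&0&2&0&12&0\\
cprty&1&1&0&19&0&5&0&2&0&12&0\\
bcrst&4&0&0&23&5&8&0&0&0&13&2\\
bcrty&2&0&0&21&1&6&0&2&0&13&0\\
bcpty&2&0&0&21&0&6&1&3&0&14&0\\
bcpry&1&0&0&20&0&4&0&6&1&14&0\\
adqrx&0&21&2&0&26&0&0&1&6&0&25\\
adrsx&0&22&3&0&28&1&0&0&6&0&26\\
adqsx&0&20&1&0&22&0&1&0&5&0&23\\ \hline
abcpq&0&0&0&19&0&0&1&17&4&18&2\\
acdpq&0&19&0&0&0&0&20&17&4&18&21
\end{array}
\end{align*}}%
Hence the rows are distinct vertices of $\mathcal{P}$, and the indicated cones are their inner normal cones. Therefore $\widehat\Sigma$ is a fan. It is regular, with any row as the function $h$.

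The boundary of $|\widehat\Sigma|$ is the union of the walls which lie in exactly one maximal cone. We find these walls using simplicial chains modulo $2$. Put
\begin{gather*}
P=qr+pr,\qquad Q=qs+st+pt,\qquad F=qr+rs+st+pt,\\
L=qrs+rst+prt,\qquad C=qrsx+prty,\\
G=rst+rty+pty+pry,\qquad H=qrx+rsx+qsx.
\end{gather*}
The sum of the maximal cones is
\begin{align*}
Z=abcP+acdQ+acL+(a+c)C+bcG+adH+(abc+acd)pq.
\end{align*}
We have $\partial P=\partial Q=p+q$, and
\begin{align*}
\partial L=P+Q,\quad\partial C=L+G+H,\quad\partial G=P+F,\quad\partial H=Q+F.
\end{align*}
It follows that
\begin{align*}
\partial Z={}&abP+cdQ+(a+b)G+(c+d)H\\
&+(bc+ad)F+(ab+bc+cd+ad)pq.
\end{align*}
This chain is invariant under $\iota$. So $\widehat\Sigma$ and $\iota(\widehat\Sigma)$ have the same boundary cones. Among them are $cdqs$, $brst$ and $abqr$, which contain $qs$, $bs$ and $bq$.

Both supports lie in the half space $\ell\ge0$. A generic point belongs to either support if and only if a generic path from it to $\{\ell<0\}$ crosses an odd number of walls of $\partial Z$. Hence the supports coincide. The union of $abcpq$ and $acdpq$ is the cone spanned by $a,b,c,d,p,q$, which is $\iota$-invariant. Therefore we also have $|\Sigma|=|\Sigma'|$.
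\end{proof}

\subsection{Proof of Proposition~\ref{prop:product}}\label{pf:product}
\begin{proof}
There are four steps.

\begin{sstep}
Choice of the weights.
\end{sstep}
Define $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ on the rays of $\Lambda_o$ by the table
\begin{align*}
\begin{array}{c|c|c|c}
v&\varphi(v_1)&\varphi(v_j),\ j\ge2&\sum_j\varphi(v_j)\\ \hline
a,b&(0,0,1)&(0,0,1)&(0,0,2)\\
c,d&(0,1,0)&(0,1,0)&(0,2,0)\\
p&(-1,1,1)&(0,0,1)&(-1,1,9)\\
q&(-1,2,0)&(0,1,0)&(-1,3,0)\\
r&(2,0,-1)& &(2,0,-1)\\
s&(3,-3,1)&(1,0,0)&(5,-3,1)\\
t&(1,-1,1)&(0,0,1)&(1,-1,2)\\
x&(1,1,-1)&(1,0,0)&(3,1,-1)\\
y&(1,-1,1)&(0,0,1)&(1,-1,6)
\end{array}
\end{align*}
together with $\varphi(o)=(-1,1,1)$ and $\varphi(w_j)=(1,1,-1)$ for $j\ge2$. The last column satisfies (\ref{eq:rel}), so the $\varphi_i$ are linear functions on $\wt N\oplus\bZ o$. Their sum is $1$ on every ray. We set
\begin{align*}
m_1=-\varphi_2-\varphi_3,\qquad m_2=-\varphi_1-\varphi_3,\qquad m=m_1+m_2.
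\end{align*}
On rays, these take the values $\varphi_1-1$, $\varphi_2-1$ and $-\varphi_3-1$.

We partition the rays into three sets. The set $R_1$ consists of $o$ and the copies of $p,q$. The set $R_2$ consists of the copies of $a,b,s,t,y$. The set $R_3$ consists of the remaining rays. Then $\varphi_i\le0$ on $R_i$, and $\varphi_i\ge0$ outside $R_i$.

\begin{sstep}\label{sstep:simplicial}
The following exterior product is not zero:
\begin{align*}
H^*(C(\Lambda_o,R_1))\otimes H^*(C(\Lambda_o,R_2))\to H^*(C(\Lambda_o,R_1\cup R_2)).
\end{align*}
\end{sstep}
Let $\Sigma_o$ be the fan obtained from $\Sigma$ by adding $oqs$, $obs$, $obq$ and their faces. The vertex $p$ is not adjacent to $q$ or $o$, so $\epsilon_p$ is a cocycle in $C(\Sigma_o,\{p,q,o\})$. No cone containing $ab$ contains $s$, $t$ or $y$, so $\epsilon_a\epsilon_b$ is a cocycle in $C(\Sigma_o,\{a,b,s,t,y\})$. The ten triangles
\begin{align*}
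abp,\ apt,\ bpt,\ ast,\ bst,\ aqs,\ abq,\ oqs,\ obs,\ obq
\end{align*}
belong to $\Sigma_o$ and form a two-sphere. The product $\epsilon_p\epsilon_a\epsilon_b$ takes the value $\pm1$ on this sphere, so it is not a coboundary.

Now let $R$ be one of these two sets of vertices, or their union, and let $\wt R$ be the set of their copies. Here $o$ is its own unique copy. In $C(\Lambda_o,\wt R)$, use the generators $\eta_v=\sum_j\epsilon_{v_j}$ and $\epsilon_{v_j}$ with $j\ge2$. The differential is multiplication by $\sum_v\eta_v$. The relations remain monomial, since $\prod_j\epsilon_{v_j}=\eta_v\prod_{j\ge2}\epsilon_{v_j}$. Hence the complex is a direct sum, indexed by the monomials in the $\epsilon_{v_j}$ with $j\ge2$. The summand of the product of all these generators is a shift of $C(\Sigma_o,R)$. These inclusions of summands respect the exterior product up to sign, which proves the claim.

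\begin{sstep}
Non-vanishing for $\Lambda_o$.
\end{sstep}
Let $K_i$ be the set of rays outside $R_i$ on which $\varphi_i$ vanishes. With $j$ always at least $2$, we have
\begin{gather*}
K_1=\{\text{all copies of }a,b,c,d\}\cup\{t_j,y_j\},\\
K_2=\{r,p_j,x_j\},\qquad K_3=\{q_1,q_2,s_j\}.
\end{gather*}
Let $\xi_i$ generate the top exterior power of the span of $K_i$, and let $d_i$ be its degree. Put $\zeta=\xi_3\wedge o\wedge\bigwedge_{j\ge2}w_j$. The three spans have as bases the vectors $a,b,c$, the vector $r$, and the vector $q$ respectively, each together with the copies of index at least $2$ in $K_i$. Since $a,b,c,q,r$ is a basis of $N$, the product $\xi_1\wedge\xi_2\wedge\zeta$ is non-zero and of top degree. As a polyvector field, it vanishes to order one along every $D_\rho$.

Let $\delta_i$ be the indicator function of $K_i$, and put
\begin{align*}
D_i&=\sum_\rho\bigl(m_i(\rho)+\delta_i(\rho)\bigr)D_\rho\qquad(i=1,2),\\
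D'&=-\sum_\rho\bigl(\varphi_3(\rho)+\delta_3(\rho)\bigr)D_\rho.
\end{align*}
Then $R(D_i)=R_i$ and $R(D')=R_1\cup R_2$. The $K_i$ are disjoint, so $D_1+D_2\le D'$. It follows that $R(D_1+D_2)=R_1\cup R_2$ as well.

Write $T$ for the tangent bundle of $X(\Lambda_o)$. The field $\xi_i$ vanishes along $D_\rho$ for $\rho\in K_i$. We therefore have morphisms of sheaves
\begin{align*}
\oO(D_i)&\to{\textstyle\bigwedge^{d_i}}T, & f&\mapsto f\chi^{m_i}\xi_i,\\
{\textstyle\bigwedge^{d_1+d_2}}T&\to\oO(D'), & \theta&\mapsto\frac{\theta\wedge\zeta}{\chi^m\,\xi_1\wedge\xi_2\wedge\zeta}.
\end{align*}
The wedge product of the first two, followed by the last, is the inclusion $\oO(D_1+D_2)\subset\oO(D')$.

By Step~\ref{sstep:simplicial} and Lemma~\ref{lem:cochain}, there are invariant classes in $H^*(\oO(D_1))$ and $H^*(\oO(D_2))$ whose product has non-zero image in $H^*(\oO(D'))$. Their images in $\HT(\Lambda_o)_{m_1}$ and $\HT(\Lambda_o)_{m_2}$ then have a non-zero product.

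\begin{sstep}
Vanishing for $\Lambda'_o$.
\end{sstep}
We first show that
\begin{align}\label{eq:acyclic}
\HT(\Lambda')_m=0,
\end{align}
where all fans are regarded in $\wt N\oplus\bZ o$. The involution $\iota$ lifts to this lattice and preserves $\varphi$, so we may prove this for $\Lambda$ instead.

Since $m(r)=m(x_1)=0$, Lemma~\ref{lem:van}~(i) allows us to delete these two rays. For the remaining cones $J$, the sets $\ol J$ range over the complex with maximal faces
\begin{align*}
abcq,\ abcp,\ acdqs,\ acdst,\ acdpt,\ apty,\ bcst,\ bcpty.
\end{align*}
We successively delete the faces containing $bs$, $bt$, $by$ and $cy$. When its turn comes, each of these edges lies in a unique maximal face, namely
\begin{align*}
bcst,\qquad bcpty,\qquad bcpy,\qquad cpty.
\end{align*}
Hence Lemma~\ref{lem:van}~(iii) applies to the corresponding cones $J$, with $\rho=t_1,y_1,p_1,p_1$ respectively. Note that $m=-2$ on these rays. After the four deletions, every maximal face contains $a$. Since $m(a_1)=-2$, Lemma~\ref{lem:van}~(ii) gives (\ref{eq:acyclic}).

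The triangle $bqs=\iota(aqs)$ belongs to $\Sigma'$. So we can define subfans of $\Lambda'_o$ by
\begin{align*}
\Xi_0=\{J\in\Lambda':\ol J\subset bqs\},\qquad
\Xi=\Xi_0\cup\{J\cup\{o\}:J\in\Pi\},
\end{align*}
and every maximal cone of $\Xi_0$ contains $b_1$. As $m(b_1)=-2$, we have $\HT(\Xi_0)_m=0$. Moreover $\Lambda'_o=\Lambda'\cup\Xi$ and $\Lambda'\cap\Xi=\Xi_0$. By (\ref{eq:acyclic}) and the Mayer--Vietoris sequence, the restriction
\begin{align}\label{eq:restrict}
\HT(\Lambda'_o)_m\to\HT(\Xi)_m
\end{align}
is an isomorphism.

On the other hand, $m_1(s_1)=2$ and $m_1(o)=-2$. After we delete $s_1$ from $\Xi$, every maximal cone contains $o$. Hence $\HT(\Xi)_{m_1}=0$ by Lemma~\ref{lem:van}~(i) and (ii). A product of classes of weights $m_1$ and $m_2$ on $X(\Lambda'_o)$ therefore restricts to zero on $X(\Xi)$. By (\ref{eq:restrict}), it is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCG} A.~Bahri, M.~Bendersky, F.~R.~Cohen and S.~Gitler, \emph{Operations on polyhedral products and a new topological construction of infinite families of toric manifolds}, Homology Homotopy Appl. \textbf{17} (2015).

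\bibitem{Bas} I.~V.~Baskakov, \emph{Cohomology of $K$-powers of spaces and the combinatorics of simplicial divisions}, Russian Math. Surveys \textbf{57} (2002).

\bibitem{BO} A.~Bondal and D.~Orlov, \emph{Derived categories of coherent sheaves}, Proceedings of the ICM (Beijing, 2002), Vol.~II.

\bibitem{Br} T.~Bridgeland, \emph{Flops and derived categories}, Invent. Math. \textbf{147} (2002).

\bibitem{CV} D.~Calaque and M.~Van den Bergh, \emph{Hochschild cohomology and Atiyah classes}, Adv. Math. \textbf{224} (2010).

\bibitem{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics 124, AMS, 2011.

\bibitem{Flip} \emph{A disconnected flip graph for $31$ points in $\mathbb{R}^4$ via toric fivefolds}, arXiv:2612.36749.

\bibitem{DWZ} W.~Donovan, C.~Wang and N.~Zhang, \emph{D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}, arXiv:2611.04118.

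\bibitem{Ew} G.~Ewald, \emph{Spherical complexes and nonprojective toric varieties}, Discrete Comput. Geom. \textbf{1} (1986).

\bibitem{FS} O.~Fujino and H.~Sato, \emph{Smooth minimal fourfolds not connected by smooth elementary flops}, arXiv:2611.24292.

\bibitem{HS} M.~Hartlieb and S.~Shah, \emph{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}, arXiv:2608.13403.

\bibitem{Huy} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem{Ka02} Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002).

\bibitem{Ka16} Y.~Kawamata, \emph{Derived categories of toric varieties III}, Eur. J. Math. \textbf{2} (2016), arXiv:1412.8040.

\bibitem{Ka17} Y.~Kawamata, \emph{Birational geometry and derived categories}, arXiv:1710.07370.

\bibitem{MSYZ} D.~Maulik, J.~Shen, Q.~Yin and R.~Zhang, \emph{The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, Invent. Math. (2025).

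\bibitem{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986).

\bibitem{PS} M.~Popa and C.~Schnell, \emph{Derived invariance of the number of holomorphic $1$-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem{Ro} R.~Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu \textbf{10} (2011).

\bibitem{Sa} F.~Santos, \emph{Non-connected toric Hilbert schemes}, Math. Ann. \textbf{332} (2005).

\bibitem{Sch} E.~Sch\"onhardt, \emph{\"Uber die Zerlegung von Dreieckspolyedern in Tetraeder}, Math. Ann. \textbf{98} (1928).

\bibitem{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift, Vol.~III, Birkh\"auser, 1990.

\bibitem{To} Y.~Toda, \emph{Stability conditions and birational geometry of projective surfaces}, Compos. Math. \textbf{150} (2014).

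\bibitem{ZZ} N.~Zhang and S.~Zhang, \emph{Counterexamples to the inequality part of the DK conjecture in every dimension at least three}, arXiv:2612.01502.

\end{thebibliography}

\end{document}
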